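\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ML{\mathcal{ML}}
\def\T{\mathcal{T}}
\def\Q{\mathcal{Q}}
\def\Y{\mathcal{Y}}
\def\N{\mathcal{N}}
\def\D{\mathcal{D}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\sys{\operatorname{sys}}

\begin{document}
\title{\textbf{Distance and intersection number in the curve complex: a central limit theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lickorish--Hempel inequality bounds distance in the curve complex by the logarithm of the intersection number. We prove a sharp converse for almost all pairs of curves. There are constants $\lambda,\sigma>0$, depending only on the surface, such that among the filling pairs with at most $N$ intersections, the distance is $\lambda\log N$ plus a Gaussian fluctuation of size $\sigma\sqrt{\log N}$. This extends Hensley's central limit theorem for the Euclidean algorithm to surfaces of higher complexity. The same law, with the same constants, holds for curves ordered by length and for translation lengths of pseudo--Anosov classes ordered by dilatation. As applications, we find the rate at which intersection numbers decrease along typical tight multigeodesics, and the limiting distribution of the Hempel distance of a Heegaard diagram.
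\end{abstract}

\section{Introduction}

Let $S=S_{g,n}$ be a connected oriented surface with genus $g$ and $n$ punctures. We use the following conventions.
\begin{itemize}
\item The complexity $\xi(S)=3g+n-3$ is at least $2$, and $h=2\xi(S)$.
\item A curve is an isotopy class of essential, non--peripheral simple closed curves. A multicurve is a nonempty set of disjoint curves, and its \emph{type} is its orbit under the mapping class group $\mathrm{Mod}(S)$.
\item Logarithms are natural unless a base is shown. We write $\N(0,\sigma^2)$ for the centered Gaussian law of variance $\sigma^2$, and $\Longrightarrow$ for convergence in distribution.
\end{itemize}

Harvey's \emph{curve complex} $C(S)$ \cite{HAR} has a vertex for each curve and a simplex for each multicurve. Let $d_S$ be the path metric on its $1$--skeleton. For sets of curves, $d_S(A,B)$ is the diameter of $A\cup B$, and $i(A,B)$ is the total geometric intersection number. Two multicurves \emph{fill} if every curve intersects one of them. The basic relation between $d_S$ and $i$ goes back to Lickorish and Hempel.

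\begin{lemma}[\cite{HEM},\cite{LIC}]\label{basic}
If $x$ and $y$ are intersecting curves, then $d_S(x,y)\leq 2\log_2 i(x,y)+2$.
\end{lemma}

Aougab \cite{AOU} and Bowditch \cite{BOW} lowered the coefficient to the order $1/\log \xi(S)$, and Aougab--Taylor \cite{AT} showed that this order is attained. No reverse inequality holds for all pairs. Choi--Rafi \cite{CR} and Watanabe \cite{W} recover $\log i(x,y)$, up to multiplicative and additive errors, by adding the large subsurface projection distances to $d_S(x,y)$. These results concern the worst case. They do not say how the two quantities in Lemma \ref{basic} compare for most pairs of curves.

On the torus this is a classical question. A pair of curves with intersection number $q$ corresponds to a fraction $p/q$, and its distance is essentially the number of steps in the nearest--integer Euclidean algorithm \cite{BHS}. For the ordinary algorithm, Heilbronn \cite{HEI} and Dixon \cite{DIX} proved that the number of steps is typically a constant times $\log q$, and Hensley \cite{HEN} proved that the fluctuations are Gaussian. Baladi--Vall\'ee \cite{BV} treated the nearest--integer algorithm as well.

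Our main result answers the question for all surfaces with $\xi(S)\geq2$.

\begin{theorem}\label{A}
There exist $\lambda,\sigma>0$, depending only on $S$, such that the following holds. Fix two types of multicurves. Choose $(x,y)$ uniformly among the finitely many $\mathrm{Mod}(S)$--orbits of filling pairs of these types with $i(x,y)\leq N$. Then, as $N\to\infty$,
$$\frac{d_S(x,y)-\lambda\log i(x,y)}{\sqrt{\log i(x,y)}}\Longrightarrow \N(0,\sigma^2).$$
\end{theorem}

In particular $d_S(x,y)=(\lambda+o(1))\log i(x,y)$ for all but a vanishing proportion of pairs. Together with Lemma \ref{basic}, this shows that the average distance is asymptotic to $\lambda\log N$.

The same constants appear in two other counting problems. We show

\begin{theorem}\label{B}
Fix a curve $x$, a type of multicurve, and a complete hyperbolic metric of finite area on $S$. Choose $y$ uniformly among the multicurves of this type with length at most $L$. Then, as $L\to\infty$,
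$$\frac{d_S(x,y)-\lambda\log L}{\sqrt{\log L}}\Longrightarrow \N(0,\sigma^2).$$
\end{theorem}

For a pseudo--Anosov class $f$, let $\ell(f)$ be the logarithm of its dilatation, and let $\tau(f)=\lim_k d_S(x,f^kx)/k$ be its stable translation length on $C(S)$.

\begin{theorem}\label{C}
Suppose $S$ is closed and $g\geq3$. Choose $f$ uniformly among the conjugacy classes of pseudo--Anosov elements with $\ell(f)\leq T$. Then, as $T\to\infty$,
$$\frac{\tau(f)-\lambda\,\ell(f)}{\sqrt{\ell(f)}}\Longrightarrow \N(0,\sigma^2).$$
\end{theorem}

Our first application concerns a tight multigeodesic $\{V_j\}$ from $x$ to $y$. Watanabe \cite{W} proved that $i(V_j,y)\leq R^j\, i(x,y)$, where $R$ is a large constant depending on $S$. For almost all pairs, these numbers in fact decrease exponentially, at a definite rate.

\begin{theorem}\label{D}
Fix $\e>0$ and two types of curves. Choose $(x,y)$ as in Theorem \ref{A}, and let $D=d_S(x,y)$. With probability tending to $1$, every tight multigeodesic $x=V_0,\dots,V_D=y$ satisfies
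$$N^{1-j/D-\e}\leq i(V_j,y)\leq N^{1-j/D+\e}\quad\text{for all } 0\leq j\leq D-2.$$
\end{theorem}

The second application is to the setting of \cite{HEM}. A \emph{cut system} on a closed surface is a multicurve $x$ whose complement is connected and planar. It determines a handlebody, and we let $\D(x)$ be the set of curves bounding disks in that handlebody. The \emph{Hempel distance} of a diagram $(x,y)$ is the least distance between a curve of $\D(x)$ and a curve of $\D(y)$.

\begin{corollary}\label{E}
Suppose $S$ is closed. For pairs of cut systems, Theorem \ref{A} remains true when $d_S(x,y)$ is replaced by the Hempel distance.
\end{corollary}

We compare these statements with earlier work on typical behavior.
\begin{itemize}
\item For \emph{random walks} on $\mathrm{Mod}(S)$, Maher proved linear growth of distance in $C(S)$ and of Hempel distance \cite{MAH1,MAH2}. Central limit theorems are due to Horbez \cite{HOR} and Mathieu--Sisto \cite{MS}. The hitting measure of a finitely supported walk is singular with respect to the Thurston measure \cite{GAD}, which governs our counting problems.
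\item For the \emph{Thurston measure}, typical Teichm\"uller rays make linear progress in $C(S)$; see \cite{DDM,GMT}. Lustig--Moriah \cite{LM} showed that large Hempel distance is generic.
\item Central limit theorems are known for H\"older observables of the Teichm\"uller flow \cite{BUF} and for the Kontsevich--Zorich cocycle \cite{AF}. The closest counting results we know are those of Arana-Herrera--Honaryar \cite{AH}, which concern homology classes. We know of no earlier central limit theorem for $d_S$ in a counting problem with $\xi(S)\geq 2$.
\end{itemize}

The proofs have two ingredients. In \S3 we prove a central limit theorem for the progress of a Teichm\"uller geodesic in $C(S)$. This quantity is discontinuous and only coarsely additive. We obtain independence by bending the geodesic at random inside its Teichm\"uller disk, a change which $C(S)$ barely detects. In \S4 we prove a transfer principle, Theorem \ref{transfer}: a random curve of length about $L$ can be coupled with a random Teichm\"uller ray, so that the curve has bounded length at time $\log L$.

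Our arguments give no rate of convergence in the counting theorems, and they do not evaluate $\lambda$ or $\sigma$. By \cite{BOW} we have $\lambda=O(1/\log\xi(S))$. We do not know whether this is the true order.

\section{Background}

This section collects the results that we use. Unless we say otherwise, $C$ and the constants in $O(\cdot)$ depend only on $S$, and they may change from line to line.

\subsection{Laminations and the Teichm\"uller flow}

Let $\ML$ be the space of measured laminations. A multicurve is a point of $\ML$ with all weights equal to $1$. Let $G$ be the quotient of $\mathrm{Mod}(S)$ by the finite kernel of its action on $\ML$. The Thurston measure $m$ is Lebesgue measure in train track coordinates. It is $G$--invariant, and $m(tE)=t^hm(E)$ for $t>0$.

For $X$ in the Teichm\"uller space $\T$, let $|\alpha|_X$ be the square root of the extremal length of $\alpha$. We have the standard inequalities
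\begin{equation}\label{ext}
i(\alpha,\beta)\leq|\alpha|_X|\beta|_X,\qquad |\alpha|_Y\leq e^{d_\T(X,Y)}|\alpha|_X .
\end{equation}

Let $\Omega\subset\ML\times\ML$ be the open set of pairs $(\alpha,\beta)$ such that $i(\alpha,\cdot)+i(\beta,\cdot)$ is positive on $\ML\setminus\{0\}$. Taking vertical and horizontal foliations identifies the space of nonzero integrable quadratic differentials with $\Omega$ \cite{GM}. Thus $q=(\alpha,\beta)\in\Omega$ has an underlying surface $X(q)\in\T$, and its area is
$$i(\alpha,\beta)=|\alpha|_{X(q)}^2=|\beta|_{X(q)}^2.$$
The action of $G$ on $\Omega$ is properly discontinuous, and it is free outside a closed null set.

The group $\mathrm{SL}_2(\mathbb R)$ acts on $\Omega$, commuting with $G$. The rotations $r_\theta$ do not change $X(q)$. The matrices $a_t=\mathrm{diag}(e^t,e^{-t})$ give the Teichm\"uller flow
$$a_t(\alpha,\beta)=(e^t\alpha,e^{-t}\beta).$$
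As $M$ ranges over $\mathrm{SL}_2(\mathbb R)$, the points $X(Mq)$ form the \emph{Teichm\"uller disk} of $q$. This is an isometrically embedded hyperbolic plane, and $d_\T(X(q),X(Mq))=\log\|M\|$.

Let $\Q$ be the quotient by $G$ of the set of differentials of area $1$. We say $\alpha\neq0$ is \emph{uniquely ergodic} if $i(\alpha,\alpha')=0$ only when $\alpha'$ is a multiple of $\alpha$.

\begin{theorem}[\cite{MAS},\cite{VEE}; see also \cite{ABEM}]\label{MV}
Almost every lamination is uniquely ergodic. On $\Omega/G$, the measure $m\times m$ is a constant multiple of $\nu\times A^{h-1}dA$, where $A$ is the area and $\nu$ is an ergodic $\mathrm{SL}_2(\mathbb R)$--invariant probability measure of full support on $\Q$.
\end{theorem}

By the Howe--Moore theorem, the flow $a_t$ and the unipotent flows are ergodic for $\nu$. The action on $L^2(\nu)$ has a spectral gap, which we use in the following form.

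\begin{theorem}[\cite{AR},\cite{AG}]\label{gap}
There is $\kappa>0$ such that, for all $b\geq 0$ and all rotation invariant $f,f'\in L^2(\nu)$ with mean zero,
$$\Big|\int f\cdot (f'\circ a_b)\,d\nu\Big|\leq Ce^{-\kappa b}\|f\|_2\|f'\|_2 .$$
\end{theorem}

We also need Mirzakhani's equidistribution theorem.

\begin{theorem}[\cite{MIR}]\label{mir}
Let $\Y$ be a type of multicurve. As $L\to\infty$, the measures $L^{-h}\sum_{y\in\Y}\delta_{y/L}$ converge vaguely to a positive multiple of $m$.
\end{theorem}

\subsection{Shadows in the curve complex}

Let $\sys X$ be the set of curves of least extremal length on $X$. This length is bounded above in terms of $S$. By \eqref{ext} and Lemma \ref{basic}, a curve of bounded length on $X$ is at bounded distance from $\sys X$. We write $d_S(X,Y)=d_S(\sys X,\sys Y)$.

\begin{theorem}[\cite{MM1}; see also \cite{RAF}]\label{shadow}
The complex $C(S)$ is Gromov hyperbolic, and $d_S(X,Y)\leq C\,d_\T(X,Y)+C$. If $Y$ lies on the Teichm\"uller geodesic from $X$ to $X'$, then
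$$d_S(X,X')=d_S(X,Y)+d_S(Y,X')+O(1).$$
\end{theorem}

\begin{theorem}[\cite{KLA}]\label{kla}
Each uniquely ergodic $\alpha$ determines a point of the Gromov boundary of $C(S)$. A sequence of curves converges to this point if and only if it converges projectively to $\alpha$.
\end{theorem}

If $q=(\alpha,\beta)$, then $i(\sys X(a_tq),\alpha)\to0$ as $t\to\infty$ by \eqref{ext}. So when $\alpha$ is uniquely ergodic, $\sys X(a_tq)$ converges to the boundary point of $\alpha$.

\subsection{Tight geodesics}

This subsection is used only in \S6. A \emph{multigeodesic} is a sequence of multicurves $\{V_j\}$ such that $d_S(v,v')=|j-k|$ for $v\in V_j$, $v'\in V_k$ and $j\neq k$. It is \emph{tight} if each interior $V_j$ is the boundary of the subsurface filled by $V_{j-1}$ and $V_{j+1}$. For a subsurface $Z$, we write $d_Z$ for the subsurface projection distance of \cite{MM2}. A curve \emph{cuts} $Z$ if its projection is nonempty. For curves which cut $Z$, the distance $d_Z$ is bounded in terms of the intersection number.

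\begin{theorem}[\cite{MM2},\cite{W}]\label{tight}
There are $M_0,R_0\geq1$, depending only on $S$, such that the following hold.
\begin{enumerate}
\item If every vertex of a geodesic from $x$ to $y$ cuts $Z\subsetneq S$, then $d_Z(x,y)\leq M_0$.
\item If $\{V_j\}$ is a tight multigeodesic from $x$ to $y$ and $V_j$ cuts $Z\subsetneq S$, then $d_Z(x,V_j)\leq M_0$ or $d_Z(V_j,y)\leq M_0$.
\item For such a multigeodesic, $i(V_{j+1},y)\leq R_0\, i(V_j,y)$ for all $j$.
\item If $d_Z(v,v')\leq k$ for all $Z\subseteq S$ cut by both curves, then $i(v,v')$ is bounded in terms of $k$ and $S$.
\end{enumerate}
\end{theorem}

The first statement is the Bounded Geodesic Image Theorem. The others are Lemma 2.8, the inequality in the proof of Theorem 6.2, and Theorem 1.5 of \cite{W}.

\section{The Teichm\"uller flow via broken geodesics}

In this section we prove the central limit theorem for the flow. For $t\geq0$, define
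$$F_t(q)=d_S\big(X(q),X(a_tq)\big).$$
This function is integer valued, $G$--invariant, and unchanged when $q$ is rescaled. So we regard it as a random variable on $(\Q,\nu)$. By Theorem \ref{shadow},
\begin{equation}\label{add}
F_{s+t}=F_s+F_t\circ a_s+O(1),\qquad |F_t-F_s|\leq C|t-s|+C,\qquad F_0\leq C.
\end{equation}

\begin{lemma}\label{drift}
There is $\lambda>0$ such that $\int F_t\,d\nu=\lambda t+O(1)$.
\end{lemma}
\begin{proof}
By \eqref{add}, the function $t\mapsto\int F_t\,d\nu$ is additive up to a bounded error. Hence it equals $\lambda t+O(1)$ for some $\lambda\geq 0$. By Theorems \ref{MV} and \ref{kla}, $F_t\to\infty$ almost everywhere. Fatou's lemma gives $\lambda>0$.
\end{proof}

We set $Z_t=F_t-\lambda t$. The next lemma is the key step. It splits $F_{s+t}$ into two nearly independent parts at a small cost.

\begin{lemma}\label{key}
Let $s,t,b\geq0$. There are random variables $A,B,H$ on a common probability space, distributed as $F_s,F_t,F_{s+t}$ respectively, such that
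\begin{itemize}
\item $\|H-A-B\|_2\leq C(1+b)$.
\item $|\mathrm{Cov}(f(A),f'(B))|\leq Ce^{-\kappa b}\|f(A)\|_2\|f'(B)\|_2$ for all functions $f,f'$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $q$ with law $\nu$, and choose two uniform angles $\theta,\theta'$, all independently. Put
$$M'=a_br_\theta a_s,\qquad p=r_{\theta'}M'q,\qquad M=a_tr_{\theta'}M'.$$
Write $M=r\,a_u\,r'$, where $u=\log\|M\|$ and the rotations $r,r'$ are measurable functions of $(\theta,\theta')$. We define
$$A=F_s(q),\qquad B=F_t(p),\qquad H=F_{s+t}(r'q).$$
The measure $\nu$ is invariant and $q$ is independent of the angles. Therefore $p$ and $r'q$ have law $\nu$, and the three laws are as stated.

\underline{\textbf{First statement}}: Lift $q$ to $\Omega$. The points $X_0=X(q)$, $X_1=X(p)$ and $X_2=X(Mq)$ lie in one Teichm\"uller disk. We have $d_\T(X_1,X_2)=t$ and $d_\T(X_0,X_2)=u$. The number $u'=d_\T(X_0,X_1)=\log\|M'\|$ satisfies $|u'-s|\leq b$.

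Write $M'=r_1a_{u'}r_2$ with $r_1,r_2$ rotations. Then $r_{\theta'}r_1$ is the rotation by a uniform angle $\omega$, and
$$\|M\|=\|a_tr_\omega a_{u'}\|\geq e^{t+u'}|\cos\omega|.$$
So $\Delta=u'+t-u$ satisfies $0\leq\Delta\leq-\log|\cos\omega|$, and $\|\Delta\|_2\leq C$.

By hyperbolicity of the disk, $X_1$ is within $\Delta+C$ of the Teichm\"uller geodesic from $X_0$ to $X_2$. Moreover $X_1$ is at distance $b$ from $X(a_sq)$. Theorem \ref{shadow} gives
\begin{align*}
F_u(r'q)=d_S(X_0,X_2)&=d_S(X_0,X_1)+d_S(X_1,X_2)+O(1+\Delta)\\
&=A+B+O(1+b+\Delta).
\end{align*}
Since $|u-s-t|\leq b+\Delta$, the same estimate holds for $H$ by \eqref{add}.

\underline{\textbf{Second statement}}: We may assume that $f(A)$ and $f'(B)$ have mean zero. Let $f_1$ and $f_2$ be the averages over rotations of $f\circ F_s\circ a_{-s}$ and $f'\circ F_t$. The differential $q'=r_\theta a_sq$ has law $\nu$ and is independent of $(\theta,\theta')$. Averaging over both angles, we find that the covariance equals $\int f_1(q')f_2(a_bq')\,d\nu(q')$. Averaging does not increase $L^2$ norms, so Theorem \ref{gap} applies.
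\end{proof}

We now iterate Lemma \ref{key}. The dyadic scheme below is modelled on the treatment of almost additive sums by Mathieu--Sisto \cite{MS}.

\begin{theorem}\label{clt}
There is $\sigma\geq0$ such that $Z_t/\sqrt t\Longrightarrow\N(0,\sigma^2)$. Moreover, the standard deviation $v(t)$ of $F_t$ satisfies $v(t)=\sigma\sqrt t+O(\log t)$ for $t\geq2$.
\end{theorem}
\begin{proof}
Let $\pi_t$ be the law of $F_t-\int F_t\,d\nu$. Let $W$ be the quadratic Wasserstein distance, that is, the least $L^2$ distance over all couplings. Centering two laws does not increase $W$. For centered laws, independent optimal couplings give
\begin{equation}\label{conv}
W(\mu_1*\mu_2,\mu_1'*\mu_2')^2\leq W(\mu_1,\mu_1')^2+W(\mu_2,\mu_2')^2 .
\end{equation}

\underline{\textbf{Step 1 (Two blocks):}} Put $U=2+s+t$, and apply Lemma \ref{key} with $b=4\kappa^{-1}\log U$. The variables $A$ and $B$ are integers in $[0,CU]$. Apply the covariance bound to indicator functions of single values. It shows that the law of $(A,B)$ is within $CU^{-2}$, in total variation, of the product of its marginals. Thus the law of $A+B$ is at $W$--distance $O(1)$ from the convolution of the laws of $A$ and $B$. We obtain
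$$W(\pi_{s+t},\pi_s*\pi_t)\leq C\log(2+s+t).$$

\underline{\textbf{Step 2 (Many blocks):}} Fix $l\geq2$, and let $e_k=W(\pi_{kl},\pi_l^{*k})$, so that $e_1=0$. For $k\geq 2$, Step 1 and \eqref{conv} give
$$e_k\leq\big(e_{\lfloor k/2\rfloor}^2+e_{\lceil k/2\rceil}^2\big)^{1/2}+C\log(kl).$$
Hence $E_j=\max_{k\leq2^j}e_k/\sqrt k$ satisfies $E_j\leq E_{j-1}+C2^{-j/2}\log(2^jl)$. Summing over $j$, we have $e_k\leq C\sqrt k\log l$ for all $k$.

\underline{\textbf{Step 3 (The limit):}} Let $\sigma_l=v(l)/\sqrt l$. If $k=\lfloor t/l\rfloor$, then $W(\pi_t,\pi_{kl})\leq Cl$ by \eqref{add}. The classical central limit theorem for $\pi_l^{*k}$ holds in the metric $W$, since the second moments converge. With Lemma \ref{drift}, this gives
$$\limsup_{t\to\infty}W\big(\text{law of }Z_t/\sqrt t,\ \N(0,\sigma_l^2)\big)\leq \frac{C\log l}{\sqrt l}.$$
The distance between $\N(0,\sigma_l^2)$ and $\N(0,\sigma_{l'}^2)$ is $|\sigma_l-\sigma_{l'}|$. So $\sigma_l$ converges to some $\sigma$, with $|\sigma_l-\sigma|\leq C\log l/\sqrt l$. Both claims follow.
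\end{proof}

Next, we show that the limit is not degenerate.

\begin{lemma}\label{positive}
We have $\sigma>0$.
\end{lemma}
\begin{proof}
Suppose $\sigma=0$. In this proof, $f\approx f'$ means that $|f-f'|\leq C$ almost everywhere, with $C$ independent of $t$.

\underline{\textbf{Step 1 (Bounded variance):}} Fix $b$ so large that the correlation of $A$ and $B$ in Lemma \ref{key} is at most $1/4$ in absolute value. Taking $s=t$, we get $v(2t)\geq\frac65v(t)-C_0$ for a constant $C_0$. If $v(t)>5C_0$ for some $t$, then $v(2^jt)$ grows exponentially in $j$. This contradicts the bound $v(2^jt)=O(\log (2^jt))$ of Theorem \ref{clt}. Hence $\sup_t\|Z_t\|_2<\infty$.

\underline{\textbf{Step 2 (A coboundary):}} The functions $\psi_T=-\frac1T\int_0^TZ_s\,ds$ are bounded in $L^2$. Let $\psi$ be a weak limit along a sequence $T\to\infty$. Fix $t$, and average the relation $Z_t+Z_s\circ a_t-Z_{s+t}\approx0$ over $s\in[0,T]$. The average differs from $Z_t-\psi_T\circ a_t+\psi_T$ by a function of $L^2$ norm $O(t/T)$. The set $\{f:|f|\leq C\}$ is weakly closed, so
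\begin{equation}\label{cob}
Z_t\approx\psi\circ a_t-\psi\quad\text{for all }t\geq0.
\end{equation}
We subtract a constant from $\psi$ so that it has mean zero.

\underline{\textbf{Step 3 ($\psi$ is bounded):}} Let
$$z=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad z_t=a_tza_{-t}.$$
Since $z_t$ tends to the identity, $Z_t\circ z\approx Z_t$ by Theorem \ref{shadow}. So \eqref{cob} gives
$$\psi\circ z-\psi\approx(\psi\circ z_t-\psi)\circ a_t.$$
The right--hand side tends to $0$ in $L^2$, by strong continuity of the action. Therefore $\psi\circ z\approx\psi$.

Since $a_twa_t=w$ and $w$ is a rotation, we have $Z_t(wa_tq)=Z_t(q)$. Applying \eqref{cob} to both sides shows that $\chi=\psi+\psi\circ w$ satisfies $\chi\circ a_t\approx\chi$. We average over $t$ and use the mean ergodic theorem to get $\chi\approx0$. That is, $\psi\circ w\approx-\psi$.

These two relations imply $\psi\circ z'\approx\psi$, where $z'=wzw^{-1}$. But $w=z'zz'$, so we also have $\psi\circ w\approx\psi$. Hence $\psi\approx0$.

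\underline{\textbf{Step 4 (Contradiction):}} By \eqref{cob}, we now have $F_t\approx\lambda t$. On the other hand, the set of $q$ for which some curve $c$ has $|c|_{X(q)}<e^{-t}$ is open and nonempty, so it has positive measure. On this set, \eqref{ext} shows that $c$ is disjoint from both $\sys X(q)$ and $\sys X(a_tq)$. Thus $F_t\leq2$ there. This is impossible for large $t$, because $\lambda>0$.
\end{proof}

Lastly, the limit law persists when we condition on both ends of the geodesic. The argument follows Eagleson \cite{EAG}. Two--ended statements of this kind for the Teichm\"uller flow were developed by Arana-Herrera--Forni \cite{AHF}.

\begin{corollary}\label{ends}
If $f\in L^1(\nu)$, $f'\in L^\infty(\nu)$ and $\zeta\in\mathbb R$, then
$$\lim_{t\to\infty}\int f\cdot(f'\circ a_t)\cdot e^{\sqrt{-1}\,\zeta Z_t/\sqrt t}\,d\nu=e^{-\sigma^2\zeta^2/2}\int f\,d\nu\int f'\,d\nu .$$
\end{corollary}
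\begin{proof}
By density we may assume that $f$ is bounded. Let $\Phi_t$ be the exponential factor, and let $z$ be a lower triangular unipotent matrix. As $t\to\infty$, we have $\Phi_t\circ z-\Phi_t\to0$ uniformly, and $f'\circ (a_tz)-f'\circ a_t\to0$ in $L^2$. Changing variables by $z$, we see that replacing $f$ by $f\circ z$ changes the integral by $o(1)$. Now average over a long segment of such $z$. By the mean ergodic theorem, we may replace $f$ by its mean.

Similarly, for fixed $s$ we have $\Phi_t\circ a_s-\Phi_t\to0$ uniformly. With $f$ constant, we may therefore replace $f'$ by $f'\circ a_s$, and then by its mean. Theorem \ref{clt} finishes the proof.
\end{proof}

\section{Theorem \ref{A} and Theorem \ref{B}}

We now pass from laminations to multicurves. Fix a type $\Y$, and scale $m$ so that the limit in Theorem \ref{mir} is $m$ itself.

\begin{definition}
A \emph{weight} is a bounded Borel function $\phi\geq0$ on $\ML$ which has bounded support, is continuous at almost every point, and satisfies $\int\phi\,dm=1$. Given a weight,
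\begin{itemize}
\item $y_L$ is the random element of $\Y$ which equals $y$ with probability proportional to $\phi(y/L)$.
\item $q=(\alpha,\beta)$ is a pair of independent laminations, each with law $\phi\, m$.
\end{itemize}
\end{definition}

Almost surely $q\in\Omega$. The law of $q$ in $\Omega/G$ is absolutely continuous with respect to the flow invariant measure $m\times m$. We will use the following consequence.

\begin{quote}
$(\ast)$ For every $\e>0$ there is $\delta>0$ such that, if $E\subset\Omega/G$ has measure less than $\delta$, then $\PP(a_tq\in E)<\e$ for all $t$.
\end{quote}

Our transfer principle is the following.

\begin{theorem}\label{transfer}
For every weight $\phi$ and every $\e>0$ there is $K$ such that, for all large $L$, we can couple $y_L$ and $q$ so that with probability at least $1-\e$,
\begin{equation}\label{coupled}
|y_L|_{X(a_{\log L}q)}\leq K\qquad\text{and}\qquad i(y_L,\beta)\geq\tfrac12L\, i(\alpha,\beta).
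\end{equation}
\end{theorem}
\begin{proof}
We prove the statement with $6\e$ in place of $\e$, where $\e$ is small. The proof has three steps.
\begin{itemize}
\item \textbf{Step 1:} We cut most of $\Omega/G$ into finitely many product boxes. For each $\beta$, they give a tiling of most of $\ML$.
\item \textbf{Step 2:} We show that $\phi$ is nearly constant on most tiles.
\item \textbf{Step 3:} We round $\alpha$ to a rescaled multicurve in its own tile.
\end{itemize}

Fix a metric on $\ML$. Almost surely, $\phi$ is positive and continuous at $\alpha$. Let $O_\alpha$ be the largest open ball about $\alpha$ on which $\sup\phi\leq(1+\e)\inf\phi$. Choose $1<\rho<2$ so that, with probability at least $1-\e$, the segment $I_\alpha=\{s\alpha:\rho^{-1}\leq s\leq\rho\}$ lies in $O_\alpha$.

\underline{\textbf{Step 1:}} A \emph{box} is a set $U\times V$ with compact closure in $\Omega$, where $U,V\subset\ML$ are Borel sets with null boundary. The area of $q$ is bounded, so its orbit stays in a part of $\Omega/G$ of finite measure. By $(\ast)$, there is a compact set of points of $\Omega$ with trivial stabilizer whose $G$--orbit contains $a_tq$ with probability greater than $1-\e$, for every $t$.

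Cover this compact set by finitely many boxes, each disjoint from its nontrivial translates, and on each of which $i(\cdot,\cdot)$ varies by a factor at most $\rho$. From each box, remove the translates of the earlier ones. Only finitely many translates meet it, and the difference of two boxes is a finite disjoint union of boxes. After discarding null boxes, we have finitely many boxes $U_k\times V_k$ such that
\begin{itemize}
\item the sets $\gamma(U_k\times V_k)$, over all $k$ and all $\gamma\in G$, are pairwise disjoint.
\item for every $t$, their union contains $a_tq$ with probability at least $1-\e$.
\end{itemize}

By Theorem \ref{mir}, we can fix $R$ such that
$$|\Y\cap RU_k|\geq(1-\e)R^hm(U_k)>0\quad\text{for all }k.$$
Put $t=\log(L/R)$. If $a_tq\in\gamma(U_k\times V_k)$, we call $P=e^{-t}\gamma U_k$ the \emph{tile} of $q$. It contains $\alpha$. Once $\beta$ is fixed, the possible tiles are the sets $e^{-t}\gamma U_k$ with $e^{-t}\beta\in\gamma V_k$, and these are pairwise disjoint. Both $\Y$ and $m$ are $G$--invariant, so every tile satisfies
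\begin{equation}\label{count}
|\Y\cap LP|=|\Y\cap RU_k|\geq(1-\e)L^hm(P).
\end{equation}

\underline{\textbf{Step 2:}} Let $\alpha'$ lie in the tile of $q$. Write $\alpha=e^{-t}\gamma u$, $\alpha'=e^{-t}\gamma u'$ and $\beta=e^t\gamma v$, where $u,u'\in U_k$ and $v\in V_k$. Then
\begin{equation}\label{small}
i(\alpha,\alpha')=e^{-2t}i(u,u')\leq K'e^{-2t},\qquad \frac{i(\alpha',\beta)}{i(\alpha,\beta)}=\frac{i(u',v)}{i(u,v)}\in[\rho^{-1},\rho],
\end{equation}
where $K'$ depends only on the boxes.

The function $i(\alpha,\cdot)+i(\beta,\cdot)$ is proper on $\ML$. So the conditions \eqref{small} on $\alpha'$ define compact sets which decrease as $t\to\infty$. When $\alpha$ is uniquely ergodic, their intersection is $I_\alpha$. If in addition $I_\alpha\subset O_\alpha$, then for all large $t$ the tile of $q$ lies in $O_\alpha$ whenever it is defined.

Call a tile \emph{good} if $\sup\phi\leq(1+\e)\inf\phi$ on it. We have shown that, for large $L$, the pair $q$ has a good tile with probability at least $1-3\e$.

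\underline{\textbf{Step 3:}} When $q$ has a good tile $P$, choose $y$ uniformly in $\Y\cap LP$. Fix $\beta$ and $y_0\in\Y$. At most one tile $P$ contains $y_0/L$. If that tile is good, then \eqref{count} bounds the conditional probability of choosing $y_0$ by
$$\frac{\int_P\phi\,dm}{|\Y\cap LP|}\leq\frac{1+\e}{1-\e}\,L^{-h}\phi(y_0/L).$$
Otherwise the conditional probability is zero. By Theorem \ref{mir}, $\sum_{y'\in\Y}\phi(y'/L)\sim L^h$. Hence, for large $L$, we choose $y_0$ with probability at most $(1+3\e)\,\PP(y_L=y_0)$.

These probabilities add up to at least $1-3\e$. So we can couple $y_L$ with $(q,y)$ in such a way that $y$ is defined and equal to $y_L$ with probability at least $1-6\e$.

On this event, $\gamma^{-1}y\in RU_k$ and $\gamma^{-1}a_tq\in U_k\times V_k$. By compactness, $|y|_{X(a_tq)}$ is bounded independently of $L$. Flowing for the further time $\log R$ multiplies this length by at most $R$. This proves the first inequality in \eqref{coupled}. The second is \eqref{small} with $\alpha'=y/L$.
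\end{proof}

\begin{corollary}\label{weighted}
For every weight and every multicurve $x$,
$$\frac{d_S(x,y_L)-\lambda\log L}{\sqrt{\log L}}\Longrightarrow\N(0,\sigma^2).$$
\end{corollary}
\begin{proof}
The distance from $x$ to $\sys X(q)$ is almost surely finite. By \eqref{coupled}, $y_L$ is at bounded distance from $\sys X(a_{\log L}q)$. So $|d_S(x,y_L)-F_{\log L}(q)|$ is bounded independently of $L$, outside an event of probability $2\e$. The image of $q$ in $\Q$ has a density $f\in L^1(\nu)$. We apply Corollary \ref{ends} with $f'=1$, and let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\phi$ be proportional to the indicator function of the set of laminations with hyperbolic length at most $1$. The boundary of this set is null by homogeneity, so Corollary \ref{weighted} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $x$ of the first type, and let $\Y$ be the second type. Orbits of pairs correspond to orbits of the stabilizer $G_x$ on $\Y$. We find a weight which counts each of these once, using the standard coordinates relative to $x$; compare \cite{ARA}.

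A lamination $\alpha$ with $(x,\alpha)\in\Omega$ is determined by a weighted filling arc system on $S\setminus x$, together with a twist parameter at each component $c$ of $x$. The Dehn twist about $c$ adds $i(\alpha,c)$ to that parameter. There are finitely many $G_x$--orbits of filling arc systems. The stabilizer of each is a finite extension of the group generated by these twists.

Take one arc system from each orbit. Give it all admissible positive weights with $i(x,\alpha)\leq1$, and all twist parameters in $[0,i(\alpha,c))$. We obtain a bounded set $\Pi\subset\ML$, which is a finite union of polytopes. Every $G_x$--orbit with $(x,\alpha)\in\Omega$ and $i(x,\alpha)\leq1$ meets $\Pi$ in a finite nonzero number $k(\alpha)$ of points.

If $\alpha$ has trivial stabilizer in $G_x$, then $k(\alpha)$ is the index of the twist group in the stabilizer of its arc system. So $1_\Pi/k$ is locally constant off a null set, and a multiple of it is a weight. For this weight, the orbit of $(x,y_N)$ is uniformly distributed as in the statement.

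By Theorem \ref{mir}, the number of orbits is asymptotic to a positive constant times $N^h$. Therefore $\log N-\log i(x,y_N)$ is bounded in probability, and the theorem follows from Corollary \ref{weighted}.
\end{proof}

\section{Theorem \ref{C}}

In this section $S$ is closed and $g\geq3$, so that $G=\mathrm{Mod}(S)$. Let $\mathcal A(T)$ be the set of conjugacy classes in Theorem \ref{C}. We use the following count.

\begin{theorem}[\cite{EM}]\label{em}
As $T\to\infty$, we have $|\mathcal A(T)|\sim e^{hT}/(hT)$.
\end{theorem}

We combine Corollary \ref{ends} with Margulis's flow box method \cite{MAR}, which was applied to the Teichm\"uller flow in \cite{HAM}. Only a lower bound is needed, because Theorem \ref{em} supplies the total.

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{em}, $T-\ell(f)$ is bounded in probability. Let $J$ be an open interval, and let $\mathcal A_J(T)\subset\mathcal A(T)$ consist of the classes with $(\tau(f)-\lambda T)/\sqrt T\in J$. Write $\N=\N(0,\sigma^2)$. It suffices to prove that
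\begin{equation}\label{goal}
\liminf_{T\to\infty}\frac{|\mathcal A_J(T)|}{|\mathcal A(T)|}\geq\N(J')\quad\text{for every compact interval }J'\subset J.
\end{equation}

\underline{\textbf{Step 1 (Flow boxes):}} Fix $\e>0$. Let $U$ and $V$ be compact convex polytopes of dimension $h-1$ in train track charts, each meeting every ray at most once. Suppose that $U\times V\subset\Omega$ and that $|\log i(u,v)|\leq\e$ on $U\times V$. For $0<\delta\leq\e$, we form the flow box
$$B=\big\{\big(e^su,\ e^{-s}v/i(u,v)\big):u\in U,\ v\in V,\ 0\leq s\leq\delta\big\}.$$
Define a measure on $U$ by $m_U(E)=m((0,1]\cdot E)$, and define $m_V$ likewise. By Theorem \ref{MV}, the lift of $\nu$ to $B$ is a constant multiple of $i(u,v)^{-h}\,dm_U\,dm_V\,ds$.

Cutting coordinate charts along fine grids, we find finitely many flow boxes whose total measure is at least $1-\e$ and whose $G$--translates are all pairwise disjoint. Fix one of them, $B$.

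\underline{\textbf{Step 2 (Closing):}} We say $f\in G$ is \emph{closing} for $B$ if $fU\subset\mathbb R_+U$ and $f^{-1}V\subset\mathbb R_+V$.

Suppose $q=(\alpha,\beta)\in B$ and $a_tq\in fB$. As in \eqref{small}, every $\alpha'\in e^{-t}fU$ has $i(\alpha,\alpha')\leq K'e^{-2t}$, while $i(\alpha',\beta)$ is bounded above and below. So if $\alpha$ is uniquely ergodic and interior to $\mathbb R_+U$, then $fU\subset\mathbb R_+U$ once $t$ is large in terms of $q$. The same argument, run backwards from $f^{-1}a_tq\in B$, gives the condition on $V$. Since the flow preserves $\nu$, the set of $q\in B$ which return at time $t$ through a non--closing element has measure $o(1)$.

Let $f$ be closing. By Brouwer's theorem, $f$ fixes the rays through some $u_f\in U$ and $v_f\in V$. It preserves $i(u_f,v_f)$, so $fu_f=e^\ell u_f$ and $fv_f=e^{-\ell}v_f$ for some $\ell$. If $fu'=cu$ with $u,u'\in U$, then intersecting both sides with $v_f$ gives
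\begin{equation}\label{scale}
|\log c-\ell|\leq2\e.
\end{equation}
Consequently $B\cap a_{-t}fB$ is empty unless $|t-\ell|\leq3\e$. If it is nonempty for a large $t$, then $f$ is pseudo--Anosov with $\ell(f)=\ell$. Its axis crosses $B$ in a flow segment of length $\delta$.

Let $q_f$ be a point of this segment. By \eqref{add}, $F_{k\ell}(q_f)=kF_\ell(q_f)+O(k)$, so $\tau(f)=F_\ell(q_f)+O(1)$. Since $B$ is compact, it follows that
\begin{equation}\label{trans}
|\tau(f)-F_t(q)|\text{ is bounded in terms of }B,\quad\text{for all }q\in B\cap a_{-t}fB.
\end{equation}

\underline{\textbf{Step 3 (Counting):}} Let $f$ be closing. The invariance of $m$ and \eqref{scale} give
$$m_U(U\cap\mathbb R_+fU)\leq e^{-h\ell+2h\e}\,m_U(U).$$
So the points of $B$ whose orbit meets $fB$ have measure at most $e^{-h\ell+4h\e}\nu(B)$. Each such orbit spends time $\delta$ in $fB$, at times $t\leq\ell+3\e$. Therefore
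\begin{equation}\label{one}
\int e^{ht}\,\nu(B\cap a_{-t}fB)\,dt\leq e^{7h\e}\,\delta\,\nu(B).
\end{equation}

Let $E_t$ be the set of $q\in B$ such that $Z_t(q)/\sqrt t\in J'$ and $a_tq\in fB$ for some closing $f$. By Corollary \ref{ends} and Step 2, we have $\nu(E_t)\to\nu(B)^2\N(J')$.

Suppose $T$ is large and $T-\log T\leq t\leq T-3\e$. By \eqref{trans}, every $f$ which occurs in $E_t$ represents a class in $\mathcal A_J(T)$. Let $k_B$ be the number of elements which occur for some such $t$. Summing \eqref{one} over them gives
$$\delta\,k_B\geq\frac{e^{-7h\e}}{\nu(B)}\int_{T-\log T}^{T-3\e}e^{ht}\nu(E_t)\,dt=\big(e^{-10h\e}\N(J')+o(1)\big)\,\nu(B)\,\frac{e^{hT}}h .$$

Now fix a class, with representative $f_0$. Suppose the axis of $\gamma f_0\gamma^{-1}$ crosses one of our boxes $B$. Then the axis of $f_0$ crosses $\gamma^{-1}B$. Distinct pairs consisting of a conjugate and a box give disjoint segments in the axis of $f_0$ modulo $\langle f_0\rangle$, which is a circle of length at most $T$. Thus each class contributes at most $T$ to the sum of the numbers $\delta\,k_B$ over all boxes. We conclude that
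$$T\,|\mathcal A_J(T)|\geq\big((1-\e)e^{-10h\e}\N(J')+o(1)\big)\frac{e^{hT}}h .$$
Theorem \ref{em} now gives \eqref{goal}, after letting $\e\to0$.
\end{proof}

\section{Application}

We fix $x$, take the weight from the proof of Theorem \ref{A}, and couple $y=y_N$ with $q=(\alpha,\beta)$ by Theorem \ref{transfer}. We write $T=\log N$ and $X_t=X(a_tq)$.

\subsection{Intersection numbers along tight multigeodesics}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\e$ be small in terms of $S$. It suffices to prove the estimate with $O(\e)$ in place of $\e$, on an event of probability at least $1-2\e$, for all large $N$.

Fix large constants $\rho$ and then $\rho'$, depending only on $S$. Since $F_t\to\infty$ almost everywhere in both time directions, there are $s>0$ and a compact set $E\subset\Q$ with $\nu(E)>0$ such that
$$F_s(p)\geq\rho'\quad\text{and}\quad F_s(a_{-s}p)\geq\rho'\quad\text{for all }p\in E.$$
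Call a time $t$ \emph{regular} if $a_tq$, rescaled to area $1$, projects into $E$. We apply Theorem \ref{transfer} and the ergodic theorems of Birkhoff and Kingman. They give a constant $K$ such that, for large $N$, all of the following hold with probability at least $1-2\e$.
\begin{itemize}
\item The inequalities \eqref{coupled} hold with $L=N$, and $i(\alpha,\beta)\geq1/K$.
\item The curves $x$ and $y$ are within $K$ of $\sys X_0$ and $\sys X_T$ respectively.
\item We have $|F_t(q)-\lambda t|\leq\e^2T$ for all $0\leq t\leq T$.
\item Every subinterval of $[0,T]$ of length $\e T$ contains a regular time.
\end{itemize}
In particular, $D=\lambda T+O(\e^2T)$. Let $\{V_j\}$ be a tight multigeodesic from $x$ to $y$, and let $t\in[\e T,(1-\e)T]$ be regular. Below, ``bounded'' means bounded independently of $N$, $t$ and $\{V_j\}$.

\underline{\textbf{Step 1 (Locating the multigeodesic):}} Pick $c\in\sys X_t$ and $c_\pm\in\sys X_{t\pm s}$. For large $N$, these curves are far from $\sys X_0$ and $\sys X_T$ compared with $K$. By Theorem \ref{shadow} and hyperbolicity, distances are additive along the sequence $x,c_-,c,c_+,y$, up to an error depending only on $S$. By the choice of $\rho$ and $\rho'$, we have:
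\begin{itemize}
\item there is $j=\lambda t+O(\e^2T)$ such that $V_j,\dots,V_{j+3}$ lie within $\rho$ of $c$.
\item geodesics from $x$ to $c_-$ and from $c_+$ to $y$ stay farther than $\rho+3$ from $c$.
\end{itemize}

\underline{\textbf{Step 2 (Bounded length):}} Let $v$ be a curve in one of $V_j,\dots,V_{j+3}$. We show that $|v|_{X_t}$ is bounded. Since $E$ is compact, $c,c_-,c_+$ belong to a filling set $\mu$ of curves of bounded length on $X_t$. The projections of $\mu$ have bounded diameter.

Let $Z\subsetneq S$ be cut by $v$, and let $z$ be a component of $\partial Z$. Every curve at distance more than $1$ from $z$ cuts $Z$. There are two cases.

\underline{If $d_S(z,c)>\rho+1$}: Every vertex of a geodesic from $c$ to $v$ cuts $Z$. So $d_Z(c,v)\leq M_0$ by Theorem \ref{tight}(1).

\underline{If $d_S(z,c)\leq\rho+1$}: By Step 1 and Theorem \ref{tight}(1), both $d_Z(x,c_-)$ and $d_Z(c_+,y)$ are at most $M_0$. By Theorem \ref{tight}(2), $d_Z(v,c_-)$ or $d_Z(v,c_+)$ is at most $2M_0$.

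In both cases $d_Z(v,\mu)$ is bounded, and so is $d_S(v,\mu)$. Theorem \ref{tight}(4) then bounds $i(v,\mu)$. As $X_t$ lies over a compact part of moduli space, $|v|_{X_t}$ is bounded.

\underline{\textbf{Step 3 (Intersection numbers):}} By \eqref{ext} and \eqref{coupled},
$$Ke^{T-t}\geq|y|_{X_t}\geq\frac{i(y,\beta)}{|\beta|_{X_t}}\geq\tfrac12\,i(\alpha,\beta)^{1/2}e^{T-t}.$$
The multicurves $V_j$ and $V_{j+3}$ fill and have bounded length on $X_t$. By compactness, $i(V_j,y)+i(V_{j+3},y)$ is within a bounded factor of $|y|_{X_t}$. By Theorem \ref{tight}(3), so is $i(V_j,y)$ alone. Thus, for large $N$,
$$\log i(V_j,y)=T-t+O(\e T)=(1-j/D)\,T+O(\e T).$$

As $t$ varies, the indices $j$ obtained in this way are $O(\e T)$--dense in $[0,D]$. Let $k\leq D-2$ be any other index. For the upper bound on $i(V_k,y)$, apply Theorem \ref{tight}(3) from the nearest earlier such index, or from $0$ if there is none. For the lower bound, apply it from $k$ to the nearest later such index, or use $i(V_k,y)\geq1$ if there is none. In each case the logarithm of the estimate changes by $O(\e T)$.
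\end{proof}

\subsection{Heegaard diagrams}

We use the theorem of Kerckhoff \cite{KER}, completed by Gadre in the appendix to \cite{LM}: for every cut system $z$, the closure of $\mathbb R_+\D(z)$ in $\ML$ has measure zero. We write $(\cdot|\cdot)_z$ for the Gromov product in $C(S)$. When an argument is a set of bounded diameter, we take the largest value over its elements.

\begin{proof}[Proof of Corollary \ref{E}]
We show that $d_S(x,y)$ minus the Hempel distance is bounded in probability. For a cut system $z$ and $p\in\Omega$, let
$$b_\pm(z,p)=\sup\big\{\big(c\,\big|\,\sys X(a_{\pm t}p)\big)_z: c\in\D(z),\ t\geq0\big\}.$$
Suppose the first lamination of $p$ is uniquely ergodic and $b_+(z,p)=\infty$. Then some sequence in $\D(z)$ converges to the boundary point of that lamination. By Theorem \ref{kla}, the lamination lies in the closure of $\mathbb R_+\D(z)$. The same reasoning applies to $b_-$ and the second lamination. There are countably many cut systems, so for almost every $p$ all the numbers $b_\pm(z,p)$ are finite.

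Fix $\e>0$, and let $K$ be given by Theorem \ref{transfer}. Let $b(p)$ be the maximum of $b_-(z,p)$ over the finitely many cut systems with $|z|_{X(p)}\leq K$, and let it be $0$ if there are none. This function is $G$--invariant and finite almost everywhere. By $(\ast)$, the variables $b(a_Tq)$ are bounded in probability, uniformly in $T$. Also $b_+(x,q)$ is almost surely finite.

Recall that $x$ and $y$ are at bounded distance from $\sys X_0$ and $\sys X_T$ with high probability. So there is $K_1$, independent of $N$, such that with probability at least $1-2\e$,
$$(c\,|\,y)_x\leq K_1\ \text{ for all }c\in\D(x),\qquad (c'\,|\,x)_y\leq K_1\ \text{ for all }c'\in\D(y).$$
By Theorem \ref{A}, $d_S(x,y)$ is much larger than $K_1$ with probability tending to $1$. In that case, hyperbolicity gives $d_S(c,c')\geq d_S(x,y)-4K_1-C$ for all such $c$ and $c'$. The Hempel distance is at most $d_S(x,y)$, because $x\subset\D(x)$ and $y\subset\D(y)$. This completes the proof.
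\end{proof}

\end{document}
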